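\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lmm}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{df}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\A{{\mathfrak A}}
\newcommand\M{{\mathfrak M}}
\newcommand\N{{\mathfrak N}}
\newcommand\Z{{\mathbf Z}}
\newcommand\calG{{\mathcal G}}
\newcommand\tr{\operatorname{tr}}
\newcommand\pf{\noindent{\it Proof:} }
\newcommand\epf{{\it End of Proof.}\medskip}

\begin{document}
\begin{center}
{\LARGE\bf Uniqueness of the Ground State\\ and an Integer Index\\[1mm]
of Antiferromagnetic Heisenberg Chains}\\
\bigskip Claude. Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract:}
We prove that the antiferromagnetic Heisenberg chain has exactly one infinite volume ground state, for every spin $S$ and every bond alternation $\delta$. No invariance is imposed on competing states. This ground state either has a spectral gap or has space-time spin correlations with a power law lower bound. To gapped unfrustrated chains we attach an integer, defined through Lee-Yang zeros, whose parity is the known twist index. It equals $0$ and $2S$ for the two fully dimerized chains. Hence for every $S$, integer spins included, the gap closes at some $\delta$, and no transition in $\delta$ is of first order.

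\section{Introduction.}
In \cite{Matsui}, T.Matsui proved that a gapped ground state of a spin chain has bounded entanglement entropy, and therefore the {\it split property}. He deduced that a translationally invariant, $SU(2)$ invariant pure ground state of a half-odd integer spin chain is gapless. The split property later became the basis of the index of Y.Ogata \cite{Ogata}. To apply such results to the Heisenberg chain itself, one has to know what its ground states are. The same difficulty appears in the work of I.Affleck and E.Lieb \cite{AL} on the conjecture of F.D.M.Haldane \cite{Haldane}, where degeneracy of the ground state remains as an alternative.

Uniqueness among all infinite volume ground states was proved for the XY chain in \cite{AM}; see \cite{Ryan} for the status of the spin $1/2$ XXZ chain. For $S=1$, OpenAI \cite{OpenAI} gave a computer assisted proof of a uniform gap on even rings. From its estimates H.Tasaki \cite{Tasaki26} derived uniqueness among translationally invariant ground states of that chain, and left the other ground states open. Our first purpose is to prove uniqueness among all ground states, for all $S$ and all bond alternations. We use neither a gap nor an exact solution.

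Our second purpose concerns the prediction of I.Affleck and F.D.M.Haldane \cite{AH} that the spin $S$ chain passes through $2S$ gapless points as the alternation varies. M.Nakamura and S.Todo \cite{NT} detected these points numerically by the sign of a twist operator, and H.Tasaki \cite{Tasaki18} made this sign a rigorous $\Z_2$ index. For integer $S$, however, the two dimerized chains have the same $\Z_2$ index, and for even $S$ the Haldane phase is expected to share it \cite{PBTO}. We show that without frustration the sign lifts to an integer, which separates these phases.

\bigskip
We now fix notation; for operator algebras we follow \cite{BR}. Let $\A$ be the quasi-local algebra of the spin $S$ chain on $\Z$, $\A_{loc}$ the strictly local observables, $\tau_j$ the translations, and $S^1_j,S^2_j,S^3_j$ the spin operators. For $-1\le\delta\le1$ set
\begin{equation}
H(\delta)=\sum_j\Phi_j,\qquad \Phi_j=J_j\,\vec S_j\cdot\vec S_{j+1},\qquad J_j=1+(-1)^j\delta .
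\end{equation}
\begin{df}
A state $\omega$ is a ground state of $H$ if $\omega(Q^*[H,Q])\ge0$ for all $Q\in\A_{loc}$. It is gapped if, for some $\gamma>0$ and all $Q\in\A_{loc}$,
\begin{equation}\label{gap}
\omega(Q^*[H,Q])\ge\gamma\,\bigl(\omega(Q^*Q)-|\omega(Q)|^2\bigr).
\end{equation}
\end{df}
We write $\Omega_\omega$ for the GNS vector and $H_\omega\ge0$ for the GNS Hamiltonian, and omit the symbol of the representation.

\begin{theorem}\label{th:unique}
For every $S$ and $\delta$, $H(\delta)$ has exactly one ground state $\omega_\delta$. It is pure, invariant under $SU(2)$ and $\tau_2$, and weak* continuous in $\delta$. There are $C,\eta>0$, depending on $S$ and $\delta$, with $|\omega_\delta(\vec S_i\cdot\vec S_j)|\le C|i-j|^{-\eta}$.
\end{theorem}
For $x=(i,t)$ and $y=(j,t')$ in $\Z\times{\mathbf R}$, let $|x-y|=\max(|i-j|,|t-t'|)$ and, with $\omega=\omega_\delta$,
$$G(x,y)=(-1)^{i-j}\bigl(\Omega_\omega,S^1_ie^{-|t-t'|H_\omega}S^1_j\Omega_\omega\bigr),\qquad
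g_\delta(R)=\max_{R\le|x-y|\le12R}G(x,y).$$
Let $\calG$ be the set of $\delta$ for which $\omega_\delta$ is gapped.
\begin{theorem}\label{th:dich}
$\calG$ is open in $[-1,1]$, and on $\calG$ the gap is locally bounded away from zero. There is $R_0=R_0(S)$ such that $\delta\notin\calG$ if and only if $g_\delta(R)>R^{-7}$ for all integers $R\ge R_0$.
\end{theorem}

We call $H=\sum_{i<j}J_{ij}\vec S_i\cdot\vec S_j$ {\it unfrustrated} if the couplings are bounded, have finite range, and satisfy $(-1)^{i-j}J_{ij}\le0$.
\begin{theorem}\label{th:index}
An integer $\nu(H)$ is attached to every unfrustrated $H$ with a unique and gapped ground state $\omega$, with the following properties.

(i) $\nu$ is constant along continuous paths of such Hamiltonians with uniform bounds on the couplings, the range and the inverse gap.

(ii) $\omega\bigl(\exp(2\pi i\sum_{j=1}^L\frac jLS^1_j)\bigr)\to(-1)^\nu$ as $L\to\infty$ through even integers.

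(iii) Writing $\nu(\delta)$ for $\nu(H(\delta))$, we have $\nu(-1)=0$, $\nu(1)=2S$, and $\nu(\delta)+\nu(-\delta)=2S$ for $\delta\in\calG$.
\end{theorem}
\begin{cor}\label{cor}
(i) For every $S$ there is $\delta\in(-1,1)$ at which $\omega_\delta$ is gapless.

(ii) If the uniform chain is gapped, then $\nu(0)=S$, and there are gapless points in both $(-1,0)$ and $(0,1)$. This is the case for $S=1$.

(iii) If $S$ is a half-odd integer, the only ground state of the uniform chain is gapless, is not split, and has unbounded entanglement entropy.
\end{cor}
The last sentence of (ii) is our only use of \cite{OpenAI}. We do not prove the Haldane gap for integer $S\ge2$, nor that the number of gapless points is $2S$.

\bigskip
In Section \ref{RP} we show that the staggered magnetization vanishes as a power of the staggered field. Section \ref{LY} contains the key lemma: under the Lee-Yang property, the magnetization controls the variation of every local observable. We treat periodic ground states in Section \ref{Per} and arbitrary ones in Section \ref{All}. Theorem \ref{th:dich} is proved in Section \ref{Dich}, and the index is constructed in Section \ref{Ind}.

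\section{Reflection Positivity and Staggered Magnetization}\label{RP}
At $\delta=\pm1$ the chain consists of independent pairs, and its only ground state is the product of their singlets. In Sections \ref{RP}, \ref{Per} and \ref{All} we fix $|\delta|<1$.

Let $H_N$ be the Hamiltonian of the ring of even length $N$, $E_N$ its lowest eigenvalue, and $K=H_N-E_N$. The ground vector $\Psi_N$ is unique \cite{LM}. The operators
$$T^1_j=(-1)^jS^1_j,\qquad T^2_j=(-1)^jS^2_j,\qquad T^3_j=S^3_j$$
are again spin operators, and $\Phi_j=-J_j(T^1_jT^1_{j+1}+T^2_jT^2_{j+1}-T^3_jT^3_{j+1})$. Set $M=\sum_jT^1_j$ and let $E_N(h)$ be the lowest eigenvalue of $H_N-hM$. Let $\{|s\rangle\}$ be the eigenbasis of the $T^3_j$ in which $T^\pm_j=T^1_j\pm iT^2_j$ have non-negative entries. In this basis the off-diagonal entries of $\Phi_j$ are non-positive, and all entries of $M$ and $e^{-tK}$ are non-negative.

The next two lemmas are forms of the inequalities of \cite{DLS}, \cite{KLS}. Cut the ring at two opposite bonds. Let $\Theta$ be the antilinear automorphism with $\Theta(\vec S_j)=-\vec S_{j'}$, where $j'$ is the mirror image of $j$. It leaves $H_N$ and $M$ invariant, and the term of a cut bond is $-J\sum_\alpha S^\alpha_j\Theta(S^\alpha_j)$.

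\begin{lmm}\label{lm:RP}
For selfadjoint $A,B,C_k,D_k$ in the left half, let $E(A,C|B,D)$ be the lowest eigenvalue of $A+\Theta(B)-\sum_kC_k\Theta(D_k)$. Then
$$2E(A,C|B,D)\ge E(A,C|A,C)+E(B,D|B,D).$$
\end{lmm}
\pf Identify vectors with matrices $c$, so that $A\Theta(B)$ acts as $c\mapsto AcB^*$. Write a ground vector as $c=udv^*$ with $u,v$ unitary and $d\ge0$. Take $udu^*$ and $vdv^*$ as trial vectors for the two terms on the right. The contributions of $A$ and $B$ agree on both sides. With $C'=u^*C_ku$ and $D'=v^*D_kv$, the remaining terms obey $2\tr(dC'dD')\le\tr(dC'dC')+\tr(dD'dD')$. \epf

\begin{lmm}\label{lm:GD}
For real $h$ and $b_j$,
$$H_N-hM+\sum_jb_j(S^3_j+S^3_{j+1})+\sum_j\frac{b_j^2}{2J_j}\ \ge\ E_N(h).$$
\end{lmm}
\pf The lowest eigenvalue of the left side attains its minimum over $b$. Choose a minimizer with the fewest non-zero entries, and suppose that some entry is non-zero. Cut the ring at that bond. For each cut bond, with left end $j$, coupling $J$ and entry $b$, take $C=\sqrt J(S^3_j+b/J)$ and $D=\sqrt JS^3_j$, and include $bS^3_j+b^2/2J$ in $A$. The two reflected operators in Lemma \ref{lm:RP} have the same form as the original one, with entry zero on the cut bonds. Both must be minimizers, and one of them has fewer non-zero entries. Hence $b=0$. \epf

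Gaussian domination was used to exclude N\'eel order on the chain in \cite{Shastry}. To obtain a power law, we combine it with the complex rotations of \cite{MS}, \cite{KT}.

\begin{pro}\label{pr:MS}
There is $\eta\in(0,1)$ with the following property. Let $L\ge1$, $N\ge2L+6$ and $0\le h\le L^{-3}$, and let $\Psi$ be a unit ground vector of $H_N-hM$. If $X$ acts trivially within distance $L+1$ of $j$, then
\begin{equation}\label{ms}
|(\Psi,T^+_jX\Psi)|\le C\|X\|L^{-\eta}.
\end{equation}
In particular, with $\kappa=\eta/3$, for large $N$,
\begin{equation}\label{press}
K-hM\ge-CNh^{1+\kappa}\qquad(1/N\le h\le1).
\end{equation}
\end{pro}
\pf The position of $j$ plays no role, so let $j=0$. For $0<\mu<1$ and $1\le t\le L$ set
$$b_i(t)=-\frac\mu2\log_+\frac L{\max(|i|,t)},\qquad a_i=b_{i-1}+b_i,\qquad W(t)=\sum_ia_i(t)S^3_i .$$
Let $K'=H_N-hM-E_N(h)$, and let $\langle\cdot\rangle_t$ be the normalized expectation in $e^{W(t)}\Psi$. This vector is annihilated by $e^WK'e^{-W}$. Comparing the selfadjoint part of that operator with $K'$, we get
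$$\langle K'\rangle_t\le C\sum_i\bigl(\cosh(a_{i+1}-a_i)-1\bigr)+Ch\sum_i(\cosh a_i-1)\le\frac{C\mu^2}t+ChL^2 .$$
By Lemma \ref{lm:GD},
$$\frac d{dt}\log\|e^{W(t)}\Psi\|=\langle\dot W\rangle_t\ge-\langle K'\rangle_t-C\sum_i\dot b_i^{\,2}\ge-\frac{C\mu^2}t-ChL^2 .$$
Since $W(L)=0$, we obtain $\|e^{W(1)}\Psi\|\le CL^{C\mu^2}$, and likewise for $-W$. As $a_0(1)=-\mu\log L$,
$$(\Psi,T^+_0X\Psi)=L^{-\mu}\bigl(e^{-W(1)}\Psi,\,T^+_0X\,e^{W(1)}\Psi\bigr).$$
A small $\mu$ gives (\ref{ms}). For (\ref{press}), take $X=1$ and $L=h^{-1/3}$, and use $E_N(h)\ge E_N-h(\Psi,M\Psi)$. \epf

\section{Lee-Yang Property}\label{LY}
We realize each spin on the symmetric subspace of $2S$ qubits, with $T^\alpha_j=\frac12\sum_a\sigma^\alpha_{j,a}$. This also defines $K$ and $M$ on the whole qubit space. Let $|0\rangle,|1\rangle=(|\!\uparrow\rangle\pm|\!\downarrow\rangle)/\sqrt2$ be the eigenvectors of $\sigma^1$. Through their components in this basis, we regard vectors, operators, and linear functionals on operators as tensors with binary indices.

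\begin{df}
A tensor $(t_x)_{x\in\{0,1\}^D}$ is Lee-Yang if $\sum_xt_xz_1^{x_1}\cdots z_D^{x_D}$ has no zero in the open unit polydisc.
\end{df}
The following facts are due to T.Asano \cite{Asano} and to M.Suzuki and M.Fisher \cite{SF}. They are presented in this language in Section 2 of \cite{WBGL}.
\begin{description}
\item[(LY1)] The tensors which are Lee-Yang or zero are closed under tensor products, contraction of two indices, and limits.
\item[(LY2)] If a functional $\rho$ is Lee-Yang, then $\rho\bigl(\bigotimes_i{\rm diag}(1,z_i)\bigr)\ne0$ when all $|z_i|<1$.
\item[(LY3)] $\exp t(\sigma^1\otimes\sigma^1+\sigma^2\otimes\sigma^2\pm\sigma^3\otimes\sigma^3)$ is Lee-Yang for $t\ge0$.
\end{description}
Clearly $z^{SN-M}=\bigotimes{\rm diag}(1,z)$ is Lee-Yang for $|z|\le1$. By the Trotter formula, so is $e^{-t(K-hM)}$ for ${\rm Re}\,h\ge0$, and so is the finite volume Gibbs operator of any unfrustrated Hamiltonian. The projection onto the symmetric subspace is a limit of ferromagnetic Gibbs operators, so it is Lee-Yang. The vectors $|\!\uparrow\rangle,|\!\downarrow\rangle$ have polynomials proportional to $1\pm z$. It follows that {\it every basis vector $|s\rangle$ is Lee-Yang.}

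In a non-zero field the Lee-Yang property yields clustering \cite{PL} and a gap \cite{RT}, \cite{BGLW}. We need an estimate which remains useful as the field vanishes. On $n$ qubits let $P=|0\cdots0\rangle\langle0\cdots0|$.

\begin{lmm}\label{lm:rigid}
Let $\rho_\lambda$, $|\lambda|<r$, be a holomorphic family of functionals on $n$ qubits, each Lee-Yang or zero, with $\rho_0(1)\ne0$. Then
$$q_\lambda=\frac{\rho_\lambda}{\rho_\lambda(P)},\qquad m_\lambda=\frac{\rho_\lambda(\frac12\sum_i\sigma^1_i)}{\rho_\lambda(1)}$$
extend holomorphically to the disc, $\|q_\lambda\|\le C_n$, ${\rm Re}\,m_\lambda\ge0$, and
\begin{equation}\label{rigid}
\Bigl\|\frac{dq_\lambda}{d\lambda}\Bigr\|\le C_n\,\frac{{\rm Re}\,m_\lambda}{r-|\lambda|}.
\end{equation}
\end{lmm}
\pf Suppose first that $\rho_\lambda(1)\ne0$. Regard $q=q_\lambda$ as a polynomial in $D=2n$ variables. Its constant term is $1$; let $c$ be its top coefficient. For $\xi$ on the unit torus,
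$$f(x):=q(x\xi)=\prod_{i=1}^D(1-\alpha_ix),\qquad|\alpha_i|\le1,\qquad\prod_i|\alpha_i|=|c| .$$
Thus $|q(\xi)|\le2^D$. By (LY2) we also have $q(\bigotimes{\rm diag}(1,x))=\prod_{i=1}^n(1-\beta_ix)$, with $|\beta_i|\le1$ and $\prod|\beta_i|=|c|$. The logarithmic derivative at $x=1$ gives
\begin{equation}\label{mc}
{\rm Re}\,m=\frac12\sum_i\frac{1-|\beta_i|^2}{|1-\beta_i|^2}\ge\frac{1-|c|^2}8 .
\end{equation}
So the singularities of $q$ and $m$ are removable, and these relations hold on the whole disc.

It suffices to prove (\ref{rigid}) at the centre of the disc. A dot denotes $\partial_\lambda$ and a prime $\partial_x$. For $|x|<1$, the function
$$k=D-\frac{2xf'}f=\sum_i\frac{1+\alpha_ix}{1-\alpha_ix}$$
is holomorphic in $\lambda$ with positive real part. Hence $|\dot k|\le2\,{\rm Re}\,k/r$ at $\lambda=0$. For the polynomial $w=\dot f'f-f'\dot f$ this reads
$$|xw(x)|\le\frac{|f|^2\,{\rm Re}\,k}r\le\frac{4^D}r\sum_i(1-|\alpha_ix|^2).$$
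Let $|x|\to1$ and use $|\alpha_i|\ge|c|$. By the maximum principle, $|w|\le D4^D(1-|c|^2)/r$ on the unit disc. Now $(\dot f/f)'=w/f^2$, $\dot f(0)=0$, and $2^{-D}\le|f|\le2^D$ for $|x|\le1/2$. Integrating, we get $|\dot q(\xi/2)|\le C_n(1-|c|^2)/r$ for every $\xi$. Cauchy's formula and (\ref{mc}) give (\ref{rigid}). \epf

We shall also use Harnack's inequality in this form: if $m(h)$ is holomorphic with non-negative real part on ${\rm Re}\,h>0$, then ${\rm Re}\,m(h)/h$ is non-increasing on $(0,\infty)$.

\section{Periodic Ground States}\label{Per}
A state is periodic if it is invariant under $\tau_\ell$ for some even $\ell$. It is then a ground state if and only if its mean energy takes the minimal value $e$ (\cite{BR}, Theorem 6.2.58). Cutting and joining intervals shows that $|E_N-Ne|\le C$.

Fix $\ell$ and an observable $A$ on a finite interval, diagonal in the basis $|s\rangle$, with $-1\le A\le1$. For $N\in\ell\Z$, let $\bar A$ be the average of the translates of $A$ by multiples of $\ell$ on the ring. For $\beta\ge1$ set
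$$[A]_{\psi,\beta}=\frac1\beta\int_0^\beta\frac{(\psi,e^{-(\beta-t)K}\bar Ae^{-tK}\psi)}{(\psi,e^{-\beta K}\psi)}\,dt .$$
\begin{pro}\label{pr:bridge}
There are numbers $\alpha(\beta,N)$ with the following property. If $\psi_N$ are unit vectors with non-negative components and $\sup_N(\psi_N,K\psi_N)<\infty$, then
$$\limsup_{N\to\infty}\bigl|[A]_{\psi_N,\beta}-\alpha(\beta,N)\bigr|\le C\beta^{-\kappa/2},$$
with $C$ independent of $\beta$.
\end{pro}
\pf Write $\psi=\psi_N$ and $K_h=K-hM$. For configurations $s,s'$, a time $t\in[0,\beta]$ and a translate $B$ of the support of $A$, define a functional on the qubits of $B$ by
$$\rho(Q)=\langle s'|e^{wM}e^{-(\beta-t)K_h}\,Q\,e^{-tK_h}e^{wM}|s\rangle,\qquad F(w,h)=\rho(1).$$
It is Lee-Yang or zero when ${\rm Re}\,w\ge0$ and ${\rm Re}\,h\ge0$. Let $q=\rho/\rho(P)$ and $p=\rho(A)/\rho(1)$, where $A$ is placed on $B$. The power series $\rho(1\pm A)$ in $(w,h)$ have non-negative coefficients. In particular $|p|\le1$ for $w,h\ge0$.

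Give $(s,s')$ a probability proportional to $\psi(s)\psi(s')F(0,0)$, choose $t$ and $B$ uniformly, and let ${\mathbf E}$ be the expectation. Then $[A]_{\psi,\beta}={\mathbf E}\,p$ at $w=h=0$. We deform $(w,h)$ to a point where $p$ does not depend on $s,s'$.

Let $m(w,h)=(\beta N)^{-1}\partial_h\log F$. This is the space-time average of the one-site magnetizations, each of which has non-negative real part by Lemma \ref{lm:rigid}. So for $w,h\ge0$ the magnetization of $B$, averaged over $t$ and $B$, is at most $Cm$. Harnack's inequality gives
\begin{equation}\label{harn}
\tfrac12\beta Nh\,m(w,h)\le\log\frac{F(w,h)}{F(w,0)}\le\log\frac{F(w,h)}{F(0,0)} .
\end{equation}

{\it Step 1: the curve $w=\beta h^2$, $0\le h\le h_*=\beta^{-1/2}$.} By Jensen's inequality the expectation of the last term of (\ref{harn}) is at most $\log Y(h)$, where
$$Y(h)=\frac{(\psi,e^{wM}e^{-\beta K_h}e^{wM}\psi)}{(\psi,e^{-\beta K}\psi)} .$$
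The denominator is at least $e^{-C\beta}$. Put $h_1=N^{-1/(1+\kappa)}$. For $h\ge h_1$, (\ref{press}) gives $\log Y(h)\le C\beta Nh^{1+\kappa}$. Since $Y$ has non-negative Taylor coefficients, it is convex, and so $\log Y(h)\le Y(h)-1\le e^{C\beta}h/h_1$ for $h\le h_1$. With $\epsilon_N=e^{C\beta}N^{-\kappa/(1+\kappa)}$ we conclude that
$${\mathbf E}\,m(\beta h^2,h)\le C(h^\kappa+\epsilon_N),\qquad\log Y(1/N)\le\epsilon_N .$$
Since $\rho(1\pm A)$ increase with $h$, the change of $p$ between $0$ and $h$ is at most $2\log\bigl(F(w,h)/F(0,0)\bigr)$. At $h=1/N$ its expectation is at most $2\epsilon_N$. For $h\ge1/N$ apply Lemma \ref{lm:rigid} on the disc with centre $h$ and radius $h/2$, on which both fields have positive real part. This gives
$${\mathbf E}\,\|q|_{h=h_*}-q|_{h=1/N}\|\le C\int_{1/N}^{h_*}(h^\kappa+\epsilon_N)\frac{dh}h\le C\beta^{-\kappa/2}+C\epsilon_N\log N .$$

{\it Step 2: $h=h_*$ and $1\le w\le\infty$.} Put $z=e^{-w}$ and replace $e^{wM}$ by $z^{SN-M}$, which does not change $q$. For $0\le z\le1/e$, all entries of $z^{S-T^1_j}$ in the basis $|s\rangle$ lie in an interval $[c,1]$ with $c>0$. With $v=\sum_s|s\rangle$ we have $(v,e^{-\beta K}v)\ge\tr e^{-\beta K}\ge1$. Hence, by (\ref{press}),
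$$\frac{F(w,h_*)}{F(w,0)}\le c^{-2N}\frac{(v,e^{-\beta K_{h_*}}v)}{(v,e^{-\beta K}v)}\le\exp\bigl(CN+C\beta Nh_*^{1+\kappa}\bigr).$$
By (\ref{harn}), $m(w,h_*)\le C\beta^{-\kappa/2}$. Apply Lemma \ref{lm:rigid} on $|z|<1$. The expected change of $q$ between $z=1/e$ and $z=0$ is at most $C\beta^{-\kappa/2}$.

{\it Step 3.} At $z=0$ both boundary vectors are multiples of the N\'eel vector $|0\cdots0\rangle$. The resulting $q_*$ and $p_*$ therefore do not depend on $s,s'$. In the eigenbasis of $\sigma^1$, after changing the sign of $|1\rangle$ on odd sites, $e^{-tK_h}$ has non-negative entries as well. So $\rho(P)\le\rho(1)$ at $z=0$, that is, $q_*(1)\ge1$. For any $w,h\ge0$ it follows that
$$|p_*-p|\le|q_*(A-p)|=|(q_*-q)(A-p)|\le2\|q_*-q\| .$$
Use this at $h=1/N$, and let $\alpha(\beta,N)$ be the average of $p_*$ over $t$ and $B$. \epf

\begin{pro}\label{pr:per}
There is exactly one periodic ground state.
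\end{pro}
\pf Existence is clear. Let $\omega$ be a ground state of period $\ell$, and define $\psi_N(s)=\omega(|s\rangle\langle s|)^{1/2}$ for configurations $s$ on $[1,N]$. For a matrix unit $e_{uu'}=|u\rangle\langle u'|$ of a subinterval, the Schwarz inequality gives
\begin{equation}\label{mod}
|\omega(e_{uu'})|\le(\psi_N,e_{uu'}\psi_N),
\end{equation}
with equality if $u=u'$. Thus $(\psi_N,\Phi_j\psi_N)\le\omega(\Phi_j)$ for $1\le j<N$, and $(\psi_N,K\psi_N)\le C$.

Suppose first that $\omega$ is extremal among ground states of period $\ell$. These form a face of the states of period $\ell$, so $\omega$ is ergodic. Hence $\|\Delta\psi_N\|\to0$, where $\Delta=|\bar A-\omega(A)|$. The diagonal operator $X=\sqrt N\Delta$ changes by $O(N^{-1/2})$ across each non-zero entry of $K$, and a row of $K$ has $O(N)$ such entries. So the selfadjoint part of $e^XKe^{-X}$ is within $C$ of $K$, and $\|e^Xe^{-tK}e^{-X}\|\le e^{Ct}$. Therefore
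$$\|1_{\{\Delta\ge2\epsilon\}}\,e^{-tK}\,1_{\{\Delta\le\epsilon\}}\|\le e^{Ct-\epsilon\sqrt N}$$
for every $\epsilon>0$. It follows that $\|\Delta e^{-tK}\psi_N\|\to0$ uniformly for $t\le\beta$, so that $[A]_{\psi_N,\beta}\to\omega(A)$.

Letting $\beta\to\infty$ in Proposition \ref{pr:bridge}, we see that $\omega(A)$ is the same for all extremal $\omega$. By the Krein-Milman theorem, and since $\ell$ is arbitrary, all periodic ground states agree on diagonal observables.

Now $\psi_N$ does not depend on $\omega$. Average its vector state over translations by multiples of $\ell$, and let $\varphi$ be a limit point. It has mean energy $e$, so it is a periodic ground state. By (\ref{mod}), $|\omega(e_{uu'})|\le\varphi(e_{uu'})$ for every ground state $\omega$ of period $\ell$. The projection onto the N\'eel vector of an interval is $P=\sum c_uc_{u'}e_{uu'}$ with all $c_u>0$. It is a global rotation of a diagonal projection, and rotations preserve the set of periodic ground states. Hence $\omega(P)=\varphi(P)$. This forces $\omega(e_{uu'})=\varphi(e_{uu'})$ for all $u,u'$. \epf

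\section{Ground States without Periodicity}\label{All}
Let $\varphi$ be the periodic ground state. By uniqueness it is invariant under $\tau_2$ and $SU(2)$, it is the limit of the vector states of $\Psi_N$, and $\varphi(\Theta(A))=\varphi(A)$ for selfadjoint $A$. We first use the chessboard argument of \cite{FILS}.

\begin{lmm}\label{lm:stab}
For selfadjoint $A\in\A_{loc}$,
\begin{equation}\label{stab}
H_\varphi+\lambda A\ge\lambda\varphi(A)-o(|\lambda|)\qquad(\lambda\to0).
\end{equation}
Moreover, $\varphi$ is pure.
\end{lmm}
\pf We may assume that $A$ is supported in $[1,\ell]$ with $\ell$ even. Take $N=2^k\ell$. Set $V_0=\lambda A$ and $V_{i+1}=V_i+\Theta_i(V_i)$, where $\Theta_i$ reflects in the bond to the right of $2^i\ell$. Let $\epsilon_i$ be the lowest eigenvalue of $K+V_i$. Lemma \ref{lm:RP} gives $2\epsilon_i\ge\epsilon_{i+1}$ for $i<k$.

The operator $V_k$ is the sum of the translates of $V_1$ by multiples of $2\ell$. Let $\chi$ be a ground state of $K+V_k$ of period $2\ell$. Then $\chi(K)\le C|\lambda|N$ and
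$$\epsilon_0\ge2^{-k}\epsilon_k\ge\tfrac12\lambda\,\chi(A+\Theta_0(A)).$$
As $k\to\infty$ and then $\lambda\to0$, every limit point of $\chi$ is a periodic ground state, hence $\varphi$. Thus $\liminf_k\epsilon_0\ge\lambda\varphi(A)-o(|\lambda|)$. Evaluate $K+\lambda A\ge\epsilon_0$ in $Q\Psi_N$ for local $Q$, and let $k\to\infty$. This gives (\ref{stab}) on the core $\A_{loc}\Omega_\varphi$.

By (\ref{stab}) with both signs of $\lambda$, the projection $\Pi$ onto $\ker H_\varphi$ satisfies $\Pi A\Pi=\varphi(A)\Pi$. As $\Omega_\varphi$ is cyclic, $\Pi$ has rank one. It belongs to the weak closure of $\A$ (\cite{BR}, Proposition 5.3.19), so the representation is irreducible. \epf

Next take two copies of the chain, with $H^{(2)}=H\otimes1+1\otimes H$ and $\chi_0=\varphi\otimes\varphi$. Let $V$ be the change of $H^{(2)}$ when the two bonds $(0,1)$ are reconnected crosswise, so that site $0$ of each copy is coupled to site $1$ of the other. If $\varphi$ were split, a unitary would exchange the two right halves. The next lemma replaces this unitary.

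\begin{lmm}\label{lm:swap}
For every $\epsilon>0$ there is a local observable $X$ of the doubled chain such that $\chi_0(X^*X)=1$ and $\chi_0(D)<\epsilon$, where $D=X^*([H^{(2)},X]+VX)$.
\end{lmm}
\pf Local vectors form a core, so it suffices to show that $0$ is in the spectrum of $H_{\chi_0}+V$. Let $\M$ be the von Neumann algebra of $(-\infty,0]$ in the representation of $\varphi$. It is a hyperfinite factor, since $\varphi$ is pure.

The semibounded operator $H_\varphi-\Phi_0$ generates automorphisms of $\M$. By the Borchers-Arveson theorem (\cite{BR}, Theorem 3.2.46), they are also generated by a positive operator $H_L$ affiliated with $\M$. Then $e^{it(H_\varphi-\Phi_0)}=e^{itH_L}e^{itH_R}$, with $H_R$ affiliated with $\M'$. Non-zero projections of $\M$ and $\M'$ have non-zero product, so $H_R$ is semibounded too.

Let $\N=\M\bar\otimes\M$. For a hyperfinite factor, multiplication identifies the minimal $C^*$-tensor product of $\N$ and $\N'$ with $C^*(\N,\N')$ \cite{Connes}, \cite{EL}. Hence $C^*(\N,\N')$ has an automorphism $\vartheta$ which fixes $\N$ and exchanges the two factors of $\N'=\M'\bar\otimes\M'$. Write $H_L^{(2)}=H_L\otimes1+1\otimes H_L$, and similarly for $H_R$ and $\Phi_0$. For large $\mu$,
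$$(H_{\chi_0}-\Phi_0^{(2)}+\mu)^{-1}=\int_0^\infty e^{-\mu t}e^{-tH^{(2)}_L}e^{-tH^{(2)}_R}dt$$
converges in norm. So it lies in $C^*(\N,\N')$ and is fixed by $\vartheta$. Also $\vartheta(\Phi^{(2)}_0)=\Phi_0^{(2)}+V$. By the Neumann series, $\vartheta$ maps $(H_{\chi_0}+\mu)^{-1}$ to $(H_{\chi_0}+V+\mu)^{-1}$. These operators therefore have the same spectrum. \epf

\noindent{\it Proof of Theorem \ref{th:unique}}

Let $\omega$ be any ground state. Consider the uniform measure on the states $\omega\circ\tau_{2k}$, $1\le k\le n$. The barycentre of any limit measure is a periodic ground state, hence $\varphi$. As $\varphi$ is pure, the limit is the point mass at $\varphi$. The same holds for negative $k$. Thus there are even integers $x_n\to-\infty$ and $y_n\to\infty$ along which the translates of $\chi=\omega\otimes\varphi$ converge to the pure state $\chi_0$.

Let $Q$ be local, and let $B_n$ be a bounded sequence whose supports have distance from $x_n$ tending to infinity. Then
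\begin{equation}\label{fact}
\chi(\tau_{x_n}(Q)B_n)-\chi_0(Q)\chi(B_n)\to0 .
\end{equation}
Indeed, for $0\le B_n\le1$, any limit point of $Q\mapsto\chi(\tau_{x_n}(Q)B_n)$ is a positive functional dominated by $\chi_0$, hence a multiple of it. The same holds at $y_n$.

Take $X$ from Lemma \ref{lm:swap}. Let $W_n$ be the unitary exchanging the two copies on $(x_n,y_n]$, and set $Y_n=W_n\tau_{x_n}(X)\tau_{y_n}(X)$. Conjugation by $W_n$ adds $\tau_{x_n}(V)+\tau_{y_n}(V)$ to $H^{(2)}$. So for local selfadjoint $A$ and large $n$,
\begin{align*}
Y_n^*[H^{(2)},Y_n]&=\tau_{x_n}(D)\tau_{y_n}(X^*X)+\tau_{x_n}(X^*X)\tau_{y_n}(D),\\
Y_n^*(1\otimes A)Y_n&=\tau_{x_n}(X^*X)\tau_{y_n}(X^*X)(A\otimes1).
\end{align*}
The GNS Hamiltonian of $\chi$ is $H_\omega\otimes1+1\otimes H_\varphi$. By $H_\omega\ge0$ and (\ref{stab}),
$$\chi(Y_n^*[H^{(2)},Y_n])+\lambda\chi(Y_n^*(1\otimes A)Y_n)\ge\bigl(\lambda\varphi(A)-o(|\lambda|)\bigr)\chi(Y_n^*Y_n).$$
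Letting $n\to\infty$ and using (\ref{fact}), we get $2\epsilon+\lambda\omega(A)\ge\lambda\varphi(A)-o(|\lambda|)$. Let $\epsilon\to0$, and then $\lambda\to0$ from both sides. This gives $\omega=\varphi$.

A limit of ground states of $H(\delta_n)$ is a ground state of $H(\lim\delta_n)$, so uniqueness implies continuity. The decay of correlations follows from (\ref{ms}) with $h=0$ and from $SU(2)$ invariance.

\noindent{\it End of Proof of Theorem \ref{th:unique}}

\section{Spectral Gap and Decay of Correlations}\label{Dich}
For $E\ge0$ we have $e^{-tE}=\pi^{-1}\int e^{ituE}(1+u^2)^{-1}du$. This expresses imaginary time correlations through the real time dynamics. Hence those of $\Psi_N$ converge to those of $\omega_\delta$, and $g_\delta(R)$ is continuous in $\delta$.

By \cite{LM}, $K$ has a unique ground vector on the whole qubit space, with non-negative components in the eigenbasis of $\sigma^3$. This vector is therefore symmetric at each site and equals $\Psi_N$. Its projection $\lim_{\beta\to\infty}e^{-\beta K}$ is Lee-Yang.

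\begin{lmm}\label{lm:two}
Let $\omega=\omega_\delta$. For $Q,Q'$ supported in a finite interval $B$ there is $C$ such that, for all $t\ge0$,
$$|(\Omega_\omega,Qe^{-tH_\omega}Q'\Omega_\omega)-\omega(Q)\omega(Q')|\le C\sum_{i,j\in B}G((i,0),(j,t)).$$
\end{lmm}
\pf On the qubits of $B$ consider the Lee-Yang tensor $\Gamma(Q,Q')=(\Psi_N,Qe^{-tK}Q'\Psi_N)$. Let $M_B=\sum_{j\in B}T^1_j$ and $\epsilon=\Gamma(M_B,M_B)$. The magnetization $m(u)$ of $\Gamma(\,\cdot\,,\bigotimes(1+u\sigma^1))$ has non-negative real part for ${\rm Re}\,u>0$. Also $m(0)=0$ and $m'(0)=2\epsilon$. Harnack's inequality gives $m(1)\le2\epsilon$, and $m(1)$ is the magnetization of $\Gamma(\cdot,P)$.

For $|\zeta_i|,|\zeta_i'|\le1/2$ and $|\lambda|<2$ put
$$Q'_\lambda=\bigotimes_i(|0\rangle+\lambda\zeta_i|1\rangle)(\langle0|+\lambda\zeta'_i\langle1|).$$
The functionals $\Gamma(\cdot,Q'_\lambda)$ are Lee-Yang, $Q_0'=P$, and $\Gamma(1,P)>0$. By Harnack's inequality on the disc, ${\rm Re}\,m_\lambda\le6\epsilon$ for $0\le\lambda\le1$. So Lemma \ref{lm:rigid} gives
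$$|\Gamma(Q,Q'_1)-q_0(Q)\Gamma(P,Q'_1)|\le C\epsilon\|Q\| .$$
The operators $Q_1'$ span all operators on $B$. Thus $\Gamma$ is within $C\epsilon$ of a bounded form of rank one, and
$$|\Gamma(Q,Q')\Gamma(1,1)-\Gamma(Q,1)\Gamma(1,Q')|\le C\epsilon .$$
Let $N\to\infty$. \epf

We now prove a finite size criterion, in the spirit of \cite{Simon}. In the rest of this section $C$ depends only on $S$.

We use the loop representation of M.Aizenman and B.Nachtergaele \cite{AN} for the qubit system at inverse temperature $\beta$. Bridges between $(j,a)$ and $(j+1,b)$ occur at Poisson rate $J_j/2$. A loop follows a time line, and crosses and reverses direction at each bridge. Each loop has weight $2$. The time ordered Gibbs expectation of $\prod_i\sigma^1(x_i)$ is the probability that every loop contains an even number of the points $x_i$. All estimates below are meant in the limit $\beta\to\infty$ followed by $N\to\infty$. In this limit $4G(x,y)$ is the sum, over the qubits at $x$ and at $y$, of the probabilities that they lie on one loop.

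Let $n$ be even. By (LY2), the expectation of $\prod_{i=1}^n(1+u\sigma^1(x_i))$ has no zero with ${\rm Re}\,u>0$. It is even in $u$, so it equals $\prod_{k=1}^{n/2}(1+c_ku^2)$ with $c_k\ge0$ (compare \cite{Newman}). The inequality of arithmetic and geometric means bounds the coefficient of $u^n$ by that of $u^2$, and gives
\begin{equation}\label{newman}
{\rm Prob}(x_1,\dots,x_n\mbox{ lie on one loop})\le\Bigl(4\max_i\sum_{k\ne i}G(x_i,x_k)\Bigr)^{n/2}.
\end{equation}

Divide time into slabs of height $t_0=1/(8eS^2)$. A {\it grid point} is a qubit at a time in $t_0\Z$. Adding a bridge multiplies the weight by at most $2$. So for $k$ distinct pairs consisting of a bond and a slab, the probability that each contains a bridge is at most $(8S^2t_0)^k=e^{-k}$. An {\it $R$-shortcut} is a slab together with $\lceil R/2\rceil$ consecutive bonds, all of which have a bridge in that slab. For $R\ge8$, an arc of a loop whose ends are at distance at least $R-2$ contains a grid point or runs through an $R$-shortcut.

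\begin{lmm}\label{lm:crit}
There is $R_0=R_0(S)$ with the following property. If $g_\delta(R)\le R^{-7}$ for an integer $R\ge R_0$, then $G$ decays exponentially, at a rate depending only on $S$ and $R$.
\end{lmm}
\pf Let $|x-y|\ge6R$, with $x$ at time $0$. A loop through $x$ and $y$ crosses the three annuli around $x$ with radii $[R,2R]$, $[3R,4R]$ and $[5R,6R]$. Unless there is an $R$-shortcut in this region, the loop contains a grid point in each annulus. Together with $x$, these are four points with mutual distances in $[R,12R]$. By (\ref{newman}),
$$G(x,y)\le CR^6g_\delta(R)^2+CR^2e^{-R/2}\le(6R)^{-7},$$
if $R_0$ is large. In particular $g_\delta(6R)\le(6R)^{-7}$. By induction, $G(x,y)\le(|x-y|/6)^{-7}$ whenever $|x-y|\ge6R$.

Now tile space-time by squares of integer side $L\ge6R$, and suppose that $k=\lfloor|x-y|/L\rfloor\ge200$. A loop through $x$ and $y$ visits a chain of $k$ distinct adjacent squares starting from that of $x$. There are at most $8^k$ such chains. At least $k/25$ squares of a chain are congruent modulo $5$ in both coordinates. Enlarge each of these by its eight neighbours. Each enlarged square contains a grid point of the loop or an $L$-shortcut, so one of the two alternatives occurs in $n=2\lfloor k/100\rfloor$ of them. For points in distinct enlarged squares, the sum in (\ref{newman}) is at most $CL^{-7}$. Therefore
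$$G(x,y)\le C\,16^k\Bigl\{(CL^2L^{-7/2})^n+(CL^2e^{-L/2})^n\Bigr\}\le Ce^{-k}$$
for a sufficiently large $L$. \epf

\noindent{\it Proof of Theorem \ref{th:dich}}

Suppose that $g_\delta(R)\le R^{-7}$ for an integer $R\ge R_0$. By Lemmas \ref{lm:crit} and \ref{lm:two}, all truncated correlations of local observables decay in imaginary time at a common rate $\gamma(S,R)>0$. By the spectral theorem, (\ref{gap}) holds with this $\gamma$.

Conversely, let $\delta\in\calG$. Then $G$ decays exponentially in $|x-y|$. This is the clustering theorem of \cite{NS} when $|t-t'|$ is at most a small multiple of $|i-j|$, and is immediate from the gap otherwise. So $g_\delta(R)<R^{-7}$ for a large $R$. By continuity, the same inequality holds near $\delta$, and the first part applies there with one $\gamma$.

\noindent{\it End of Proof of Theorem \ref{th:dich}}

\section{Integer Index}\label{Ind}
Let $H$ be unfrustrated, with a unique ground state $\omega$ satisfying (\ref{gap}). Being unique, $\omega$ is $SU(2)$ invariant and is a limit of finite volume Gibbs states. Its restrictions to finite intervals are therefore Lee-Yang. By (LY2), the polynomial
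$$Z(z_1,\dots,z_L)=\omega\Bigl(\prod_{j=1}^Lz_j^{S-T^1_j}\Bigr)$$
has no zero in the open polydisc. Let $\arg Z$ be the branch vanishing at the origin. It extends continuously to the points $z$ of the closed polydisc where $Z(z)\ne0$. It can be computed along the segment from $0$ to $z$, so it is continuous in $\omega$ as well. The coefficients of $Z$ are non-negative. Hence $\arg Z(\bar z)=-\arg Z(z)$, and adding a site with $z_j=1$ does not change $\arg Z$.

For $\theta\in{\mathbf R}^L$ let $U_\theta=\exp(i\sum_j\theta_jS^1_j)$ and $z_j=\exp(-i(-1)^j\theta_j)$. Then
$$\omega(U_\theta)=\exp\Bigl(iS\sum_j(-1)^j\theta_j\Bigr)Z(z).$$
This number is real, by invariance under a rotation through $\pi$. When it is non-zero,
\begin{equation}\label{wind}
n(\theta)=\frac1\pi\Bigl(S\sum_j(-1)^j\theta_j+\arg Z(z)\Bigr)
\end{equation}
is an integer, locally constant in $(\omega,\theta)$, and the sign of $\omega(U_\theta)$ is $(-1)^{n(\theta)}$. Appending a site $j$ with $\theta_j=2\pi$ adds $(-1)^j2S$ to $n$.

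\medskip
\noindent{\it Proof of Theorem \ref{th:index}}

Let $L$ be even, $\theta_0=0$ and $\theta_L=2\pi$, and put ${\mathcal E}(\theta)=\sum_{j=1}^L(\theta_j-\theta_{j-1})^2$. As in \cite{AL}, a rotation through $2\pi$ acts trivially on observables, and terms of first order in the differences of $\theta$ cancel in the sum below. This gives
$$\|U_\theta^*[H,U_\theta]+U_\theta[H,U_\theta^*]\|\le C{\mathcal E}(\theta).$$
By (\ref{gap}),
\begin{equation}\label{lsm}
1-\omega(U_\theta)^2\le C{\mathcal E}(\theta)/\gamma .
\end{equation}
Thus $n$ is defined and constant on the convex set $\{{\mathcal E}(\theta)<\gamma/C\}$, which contains $\theta_j=2\pi j/L$ for large $L$. Appending two sites with angle $2\pi$ changes neither ${\mathcal E}$ nor $n$. So this constant does not depend on $L$, and we call it $\nu(H)$.

Statement (ii) follows from (\ref{lsm}). Along a path as in (i), one $\theta$ serves for all parameters, and $\omega$ is continuous by uniqueness. This proves (i).

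For $\delta=\pm1$, the polynomial $Z$ is the product of $f(z_jz_{j+1})$ over the singlet bonds, where $f(x)=(1+x+\cdots+x^{2S})/(2S+1)$ and $z_j=1$ outside $[1,L]$. We have $\arg f(e^{-iu})=-Su$ for small $u$. With $\theta_j=2\pi j/L$, each singlet inside $[0,L]$ therefore contributes zero to (\ref{wind}). For $\delta=-1$ there are no others. For $\delta=1$ the singlet on $(L,L+1)$ contributes $2S$.

Finally, $\omega_{-\delta}=\omega_\delta\circ\tau_1$ by uniqueness. Together with rotation invariance this gives
$$Z_{-\delta}(z_1,\dots,z_L)=Z_\delta(1,z_1,\dots,z_L).$$
Let $\theta'=(0,\theta_1,\dots,\theta_L)$. The shift reverses the signs $(-1)^j$, so $n_{-\delta}(\theta)=-n_\delta(\theta')$. Appending the site $L+2$ with angle $2\pi$ shows that $\nu(\delta)=n_\delta(\theta')+2S$. Hence $\nu(\delta)+\nu(-\delta)=2S$.

\noindent{\it End of Proof of Theorem \ref{th:index}}

\medskip
\noindent{\it Proof of Corollary \ref{cor}}

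By Theorems \ref{th:dich} and \ref{th:index}, $\nu$ is locally constant on $\calG$. Since $\nu(-1)\ne\nu(1)$, we obtain (i).

If $0\in\calG$, then $\nu(0)=S$, which differs from both $0$ and $2S$. For $S=1$, the gap of $H_N$ is bounded below for large even $N$ \cite{OpenAI}, and (\ref{gap}) passes to the limit. This proves (ii).

If $S$ is a half-odd integer, $\nu(0)=S$ is impossible, so $\omega_0$ is gapless. It is pure and invariant under translations and $SU(2)$. Such a state is not split \cite{Split}, whereas a pure state with bounded entanglement entropy is split \cite{Matsui}. This proves (iii).

\noindent{\it End of Proof of Corollary \ref{cor}}

\end{document}
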